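\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\En}{\mathcal E}
\newcommand{\Adm}{\mathcal A}
\newcommand{\Nk}{\mathcal N}
\newcommand{\Rot}{\mathcal R}
\newcommand{\Len}{\mathcal L}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Broadening necks in three-dimensional nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an infinite bar in tension, with free lateral surface and no body force, using the full equations of three-dimensional finite elasticity. The material is isotropic and polyconvex, it may be compressible or incompressible, and its uniaxial response has a Maxwell line. For every Lipschitz cross-section we construct solitary necks of arbitrarily large length, under loads that tend to the Maxwell load. They are orientation preserving, almost everywhere injective weak equilibria. If the cross-section is star-shaped and has a line of symmetry, then the family contains necks of every large nominal length, and their shoulders converge strongly to energy minimizing fronts. No smallness, slenderness or higher-gradient regularization is assumed. Thus broadening, which had been established for the scalar problem of anti-plane shear, occurs for the full elastostatic system.
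\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to prove that equilibria of the three-dimensional equations of elasticity can broaden. A family of spatially localized solutions \emph{broadens} if it remains bounded while its effective supports become arbitrarily long, so that suitable translates converge to a front. Hogancamp \cite{Hog} constructed such a family for anti-plane shear under a live body force. He presented anti-plane shear as a pilot problem: it reduces the elastostatic system to one scalar equation, to which maximum principles and Schauder theory apply.

The classical setting for broadening in a solid is the tension test. When the load--stretch curve of a bar rises, falls and rises again, a localized neck is expected to form. As the load approaches the value given by Maxwell's equal area rule, the neck should stop deepening and begin to lengthen. This is the standard elastic description of cold drawing \cite{Er,Col,HN}. It is essentially vectorial, since the falling load is made possible by lateral contraction and involves no loss of ellipticity.

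There are three obstacles to a proof. The system has no maximum principle and no regularity theory for large data. Solitary necks are expected to be saddle points of an energy that is not differentiable on any Sobolev space, so neither direct minimization nor the usual mountain pass theorem produces them. Finally, cutting off a deformation destroys the constraint on its determinant.

We deal with the first obstacle by showing that the radius of gyration of the deformed cross-section behaves like a scalar order parameter. For the second, we maximize a penalized energy over the \emph{load} and then minimize over deformations. The maximum is lower semicontinuous in the deformation. It is attained at a single load, and as a result the minimizer is an exact equilibrium, with no Lagrange multiplier. For the third, we join a front to a reversed copy of itself without a cutoff, by pulling it back through an immersion that makes a U-turn inside the bar.

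\subsection{The problem}
Let $\Omega=\R\times\omega$, where $\omega\subset\R^2$ is a bounded Lipschitz domain, scaled so that $|\omega|=1$. Let $\GG=GL^+(3)$ for a compressible material and $\GG=SL(3)$ for an incompressible one. Its Lie algebra $\mathfrak g$ consists of all matrices in the first case and of the traceless ones in the second. We impose the following standard conditions on the stored energy $W\in C^\infty(\GG)$; compare \cite{Ball77,Ball02}.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $W(QFR)=W(F)$ for all $Q,R\in SO(3)$.
\item\label{W2} $W(F)=c_*|F|^p+h(F,\cof F,\det F)$, where $p>3$, $c_*>0$, and $h:\R^{19}\to[0,\infty]$ is convex and lower semicontinuous, with $h(F,\cof F,\det F)<\infty$ exactly when $F\in\GG$.
\item\label{W3} For $k=1,2$, $F\in\GG$ and $H\in\mathfrak g$,
\[
\Big|\frac{d^k}{ds^k}W(e^{sH}F)\big|_{s=0}\Big|\le C|H|^k(1+W(F)).
\]
\end{enumerate}
Let $\mathcal U$ be the manifold of uniaxial states $\diag(\lambda,\mu,\mu)\in\GG$ with $\lambda,\mu>0$. Our structural assumption is the existence of a Maxwell load.
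\begin{enumerate}[label=(M)]
\item\label{M} There is $P_*>0$ such that $W(F)-P_*F_{11}$ attains its minimum $w_*$ over $\mathcal U$ at exactly two points $A_\pm=\diag(\lambda_\pm,\mu_\pm,\mu_\pm)$, with $\lambda_-<\lambda_+$. Both are nondegenerate critical points on $\mathcal U$.
\end{enumerate}
For $P$ near $P_*$, the implicit function theorem continues $A_-$ to a smooth curve $A(P)\in\mathcal U$ of critical points of $W(F)-PF_{11}$. The map $x\mapsto A(P)x$ is the homogeneous, unnecked state under the load $P$.

For an incompressible material put $w(\lambda)=W(\diag(\lambda,\lambda^{-1/2},\lambda^{-1/2}))$. Condition \ref{M} holds whenever the load $w'$ rises, falls and rises, in the sense that
\begin{equation}\label{updown}
w''<0\ \text{ on }(\lambda_1,\lambda_2),\qquad w''>0\ \text{ off }[\lambda_1,\lambda_2],\qquad w'(\lambda_2)>0 .
\end{equation}
Indeed, for $w'(\lambda_2)<P<w'(\lambda_1)$ the function $w-P\lambda$ then has exactly two local minima. Both are nondegenerate, and the difference of their values changes sign as $P$ crosses this range.

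As an example, take the energy of Carroll's form \cite{Car}
\begin{equation}\label{carroll}
W(F)=\varepsilon\big(a|F|^2+|F|^8\big)+|\cof F|,\qquad F\in SL(3),\quad a\ge0 .
\end{equation}
Conditions \ref{W1}--\ref{W3} are immediate. Here $w=\varepsilon w_1+w_0$, where $w_1''>0$ and
\[
w_0=(2\lambda+\lambda^{-2})^{1/2},\qquad w_0''=(2\lambda^{-6}+8\lambda^{-3}-1)/w_0^3 .
\]
The ratio $-w_0''/w_1''$ has a single zero $\lambda_0>1$, which is simple. It is positive exactly on $(\lambda_0,\infty)$, and it tends to zero at infinity with negative derivative. Since also $w'>0$ on $(1,\infty)$, \eqref{updown} holds for all small $\varepsilon>0$. The draw ratio $\lambda_+/\lambda_-$ exceeds $\lambda_2/\lambda_1$, which tends to infinity as $\varepsilon\to0$.

Write $\Omega_I=I\times\omega$. The class $\Adm$ of \emph{admissible deformations} consists of the maps $u:\Omega\to\R^3$ that lie in $W^{1,p}(\Omega_I)$ for each bounded interval $I$, satisfy $\nabla u\in\GG$ almost everywhere, and are injective off a null set. Define the stresses $\tau(F),\Sigma(F)\in\mathfrak g$ by
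\[
\tau(F):H=\frac d{ds}W(e^{sH}F)\big|_{s=0},\qquad
\Sigma(F):H=\frac d{ds}W(Fe^{sH})\big|_{s=0}\qquad(H\in\mathfrak g).
\]
In the compressible case $\tau=DW(F)F^T$ and $\Sigma=F^TDW(F)$. We call $u\in\Adm$ an \emph{equilibrium} if $W(\nabla u)$ is integrable on bounded sets, $|u(x)|\to\infty$ as $|x_1|\to\infty$, and
\begin{subequations}\label{equil}
\begin{align}
\int_\Omega\tau(\nabla u):(\nabla\varphi)(u)\,dx&=0&&\text{for all }\varphi\in C_c^\infty(\R^3;\R^3),\label{cauchy}\\
\int_\Omega\big(W(\nabla u)I-\Sigma(\nabla u)\big):\nabla\xi\,dx&=0&&\text{for all }\xi\in C_c^\infty(\Omega;\R^3).\label{eshelby}
\end{align}
\end{subequations}
In the incompressible case $\varphi$ and $\xi$ are taken divergence free, which eliminates the pressure. Equation \eqref{cauchy} is the balance of forces in the deformed configuration. It includes the natural boundary condition on the lateral surface, because $\varphi$ need not vanish there. Equation \eqref{eshelby} is the energy--momentum equation. These are the two weak forms that Ball derives for minimizers of such energies \cite{Ball02}.

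\subsection{Main results}
Let $\Rot$ be the group of rotations about $e_1$, and set
\[
K_\pm=\Rot A_\pm,\qquad g(F)=W(F)-P_*F_{11}-w_*,\qquad \En(y)=\int_\Omega g(\nabla y)\,dx .
\]
We will see that $g\ge0$. A \emph{transition} is a map $z\in\Adm$ with
\[
\En(z)+\int_{\{x_1<0\}}\dist^2(\nabla z,K_-)\,dx+\int_{\{x_1>0\}}\dist^2(\nabla z,K_+)\,dx<\infty .
\]
Let $\sigma$ be the infimum of $\En$ over transitions. A transition of energy $\sigma$ is a \emph{Maxwell front}.

\begin{theorem}[Solitary necks]\label{thm1}
Assume \ref{W1}--\ref{W3} and \ref{M}. There are an unbounded set $\Len\subset(1,\infty)$, which is a union of unit intervals, and a family
\[
\mathcal C=\{(u_\ell,P_\ell):\ell\in\Len\}\subset\Adm\times(0,\infty)
\]
in which every $u_\ell$ is an equilibrium. Its members are distinct modulo translations and axial rotations. The following hold with $C$ independent of $\ell$.
\begin{enumerate}[label=\textup{(\alph*)}]
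\item\label{loc} \textup{(Localization)} There is a bounded open set $J_\ell\subset\R$ such that $\big||J_\ell|-\ell\big|\le C\sqrt\ell$ and
\[
\int_{J_\ell\times\omega}\dist^2(\nabla u_\ell,K_+)\,dx+\int_{(\R\setminus J_\ell)\times\omega}\dist^2\big(\nabla u_\ell,\Rot A(P_\ell)\big)\,dx\le C .
\]
\item\label{load} \textup{(Bounds on the load)} $|P_\ell-P_*|\le C/\ell$.
\item\label{bdd} \textup{(Bounds on the deformation)} $\int_{\Omega_I}W(\nabla u_\ell)\,dx\le C$ for every unit interval $I$.
\item\label{almost} \textup{(Almost minimality)} If $v\in\Adm$ agrees with $u_\ell$ outside a bounded set and has locally finite energy, then
\[
\int_\Omega\big(W(\nabla v)-W(\nabla u_\ell)\big)\,dx\ge-\frac C\ell\Big(\int_{\{v\ne u_\ell\}}\big(1+W(\nabla u_\ell)+W(\nabla v)\big)\,dx\Big)^2 .
\]
\item\label{broad} \textup{(Broadening)} Every sequence $\ell_n\to\infty$ in $\Len$ has a subsequence along which $u_{\ell_n}(\cdot+s_ne_1)-b_n$ converges locally uniformly to a transition, for suitable $s_n\in\R$ and $b_n\in\R^3$.
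\end{enumerate}
\end{theorem}

The second theorem identifies the limit. It uses a geometric condition satisfied by discs, ellipses, rectangles and regular polygons:
\begin{equation}\label{sym}
\theta\omega\subset\omega\ \text{ for }0\le\theta\le1,\qquad \omega\text{ is invariant under }(x_2,x_3)\mapsto(x_2,-x_3).
\end{equation}
The \emph{mirror image} of $y$ is $x\mapsto\Pi y(\Pi x)$, where $\Pi=\diag(-1,1,1)$.

\begin{theorem}[Convergence to Maxwell fronts]\label{thm2}
Assume \ref{W1}--\ref{W3} and \ref{M}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{front} \textup{(Fronts)} For every $\omega$, we have $0<\sigma<\infty$, a Maxwell front exists, and every Maxwell front is an equilibrium.
\item\label{all} \textup{(All large lengths)} If \eqref{sym} holds, then in Theorem~\ref{thm1} one can take $\Len=[\ell_0,\infty)$.
\item\label{strong} \textup{(Strong convergence)} Suppose that \eqref{sym} holds and $\ell_n\to\infty$. Along a subsequence there are $s_n^1,s_n^2\in\R$ with $s_n^2-s_n^1=\ell_n+O(\sqrt{\ell_n})$, and $b_n^1,b_n^2\in\R^3$, such that
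\[
u_{\ell_n}(\cdot+s_n^je_1)-b_n^j\to y^j\quad\text{strongly in }W^{1,p}(\Omega_I),\qquad j=1,2,
\]
for every bounded interval $I$. Here $y^1$ is a Maxwell front and $y^2$ is the mirror image of a Maxwell front.
\end{enumerate}
\end{theorem}

Some comments on the scope of these results are needed. The solutions are weak; smoothness is not known even for absolute minimizers in this class of materials. In the incompressible case with $p>6$, which includes \eqref{carroll}, they are homeomorphisms of $\Omega$ onto its image. Indeed, their distortion $|\nabla u|^3$ is then locally in $L^q$ with $q>2$, so they are open maps by \cite{VM}, and an open admissible map is injective. We do not prove that $\mathcal C$ is connected, or that it joins the small necks expected near the maximum load. In these respects the scalar theory of \cite{Hog} gives more. Without \eqref{sym}, we do not claim that the limit in Theorem~\ref{thm1}\ref{broad} is an equilibrium.

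\subsection{History}
Ericksen \cite{Er} analyzed the coexistence of two stretches at the Maxwell load in a one-dimensional bar. Necks have been constructed in rod theories and in gradient theories, where equilibrium is governed by ordinary differential equations; see Antman \cite{Ant}, Coleman \cite{Col} and Owen \cite{Owen}. Hutchinson and Neale \cite{HN} studied neck propagation in three dimensions by means of jump conditions and approximate solutions. Formal reductions and weakly nonlinear expansions are developed in \cite{AH,GB,WF}. For the exact equations, Mielke \cite{Mie} obtained small necks in a strip near the maximum load by center manifold reduction. Sivaloganathan and Spector \cite{SS} gave conditions under which the homogeneous extension of a cylinder is a global minimizer, and Lemma~\ref{wells} below is in the same spirit.

The general global continuation theory of Healey and Simpson \cite{HS} concerns bounded bodies and leaves several alternatives open. The sharper results on unbounded domains in \cite{Hog,CWW} are for anti-plane shear. We know of no earlier construction of large solitary necks in three-dimensional elasticity.

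The closest variational work is that of Mora and M\"uller \cite{MM}, who studied transitions along a rod whose stored energy has two incompatible wells. Our $W$ is polyconvex and the two wells are created by the load, but Theorem~\ref{thm2}\ref{front} is of a similar nature and is the easiest of our results. We rely on the rigidity estimate of Chaudhuri and M\"uller \cite{CM}. That incompatible wells produce metastability, as in \eqref{tail} below, is an idea of Ball and James \cite{BJ}. Lemma~\ref{split} is a concentration-compactness argument \cite{Lio}, and the way we differentiate a maximum is Danskin's \cite{Dan}. Lifting a map close to the identity through an immersion is a device from Kirby's torus trick \cite{Kir}.

\subsection{Preliminaries}
We write $x=(x_1,x')$ and $y=(y_1,y')$, denote by $F'$ the lower right $2\times2$ block of $F$, and set
\[
K=K_-\cup K_+,\qquad\kappa=\lambda_+-\lambda_->0,\qquad\mathcal Q=\{Q\in O(3):Qe_1=\pm e_1\}.
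\]
Local convergence always means convergence on $\Omega_I$ for every bounded interval $I$. Admissible maps are continuous on $\overline\Omega$ because $p>3$. The positive constants $c,C$ depend only on $W$, $P_*$ and $\omega$.

By \ref{W1} we have $W(F^T)=W(F)$, so \ref{W3} also holds with $Fe^{sH}$ in place of $e^{sH}F$. Gronwall's inequality and the polar decomposition then give
\begin{equation}\label{doubling}
1+W(MFN)\le C_{\mathcal K}(1+W(F))\qquad\text{for $M,N$ in a compact set }\mathcal K\subset\GG .
\end{equation}

\subsection{Plan of the article}
Section~\ref{sec2} contains pointwise estimates on the energy density. Section~\ref{sec3} describes deformations of finite energy and their compactness properties. The necks are constructed in Section~\ref{sec4}, and the U-turn in Section~\ref{sec5}. Section~\ref{sec6} assembles the proofs of the two theorems. The results that these proofs quote are stated in the appendix.

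\section{Homogeneous states}\label{sec2}

\subsection{The wells}
Although \ref{M} concerns only uniaxial states, it controls $g$ on all of $\GG$.

\begin{lemma}[Two wells]\label{wells}
The function $g$ vanishes on $K$, and for all $F\in\GG$,
\begin{equation}\label{coerc}
g(F)\ge c\dist^2(F,K),\qquad c(1+W(F))\le1+g(F)\le C(1+W(F)).
\end{equation}
Moreover, $\mu_-\ne\mu_+$.
\end{lemma}

\begin{proof}
That $g=0$ on $K$ follows from \ref{W1}. Let $\nu_1\ge\nu_2\ge\nu_3$ be the singular values of $F$. Put $\mu=\sqrt{\nu_2\nu_3}$ and $U=\diag(\nu_1,\mu,\mu)\in\mathcal U$. Both matrices $U\pm(\nu_2-\nu_3)e_2\otimes e_3$ have the same singular values as $F$. The function $W-c_*|\cdot|^p$ is isotropic and convex on the rank-one segment joining them, so its value at $U$ is at most its value at $F$. Hence
\begin{equation}\label{three}
g(F)\ge g(U)+P_*(\nu_1-F_{11})+c_*\Big[\big(|U|^2+(\nu_2-\nu_3)^2\big)^{p/2}-|U|^p\Big].
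\end{equation}
All three terms are nonnegative, so $g\ge0$. The second part of \eqref{coerc} now follows from $W\ge c_*|F|^p$.

By \ref{W2}, the sublevel sets of $g$ are compact in $\GG$. Suppose that $g=g(F)$ is small. The first and third terms in \eqref{three}, together with \ref{M}, give $(\nu_1,\nu_2,\nu_3)=(\lambda_\pm,\mu_\pm,\mu_\pm)+O(\sqrt g)$ for one choice of sign. The second gives $F_{11}=\nu_1+O(g)$. Since $|Fe_1|$ and $|F^Te_1|$ are at most $\nu_1$, the other entries in the first row and column are $O(\sqrt g)$. Singular values are Lipschitz functions of the matrix, so those of $F'$ are $\mu_\pm+O(\sqrt g)$. Also $\det F'>0$. Thus $\dist(F,K_\pm)\le C\sqrt g$. If $g(F)$ is not small, then $\dist^2(F,K)\le C(1+W(F))\le Cg(F)$.

Finally, if $\mu_-=\mu_+$, then $A_+-A_-$ has rank one. By \ref{W2}, $g$ is strictly convex on the segment from $A_-$ to $A_+$. It would then be negative at the midpoint, which is impossible.
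\end{proof}

\subsection{Dependence on the load}
The state at infinity changes with the load. To work in a fixed class of maps, we write a deformation under the load $P_*+t$ as $u=M_ty$, where
\[
M_t=A(P_*+t)A_-^{-1}\in\mathcal U,\qquad|t|\le\delta_0,
\]
and $\delta_0>0$ is small. This substitution preserves $\Adm$. The normalized energy density becomes
\begin{equation}\label{Gdef}
G(F,t)=g(M_tF)-g(M_tA_-)-t\big((M_tF)_{11}-(M_tA_-)_{11}\big).
\end{equation}
It differs from $W(M_tF)-(P_*+t)(M_tF)_{11}$ by a function of $t$ alone. We have $G(\cdot,0)=g$ and
\begin{equation}\label{Gsym}
G(RQFQ^T,t)=G(F,t)\qquad\text{for }R\in\Rot,\ Q\in\mathcal Q .
\end{equation}
We will also need the effect of an axial dilation. Let
\[
D_s=\diag(e^s,1,1),\qquad q(F,t)=\frac d{ds}G(D_sFD_s^{-1},t)\big|_{s=0}.
\]

\begin{lemma}[Load derivatives]\label{Glem}
For $F\in\GG$ and $|t|\le\delta_0$,
\begin{align}
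|\partial_tG(F,t)|+|\partial_t^2G(F,t)|&\le C\big(g(F)+\min\{1,\dist^2(F,K_-)\}\big),\label{G1}\\
|\partial_tG(F,0)+\kappa|&\le C\big(g(F)+\dist(F,K_+)\big),\label{G2}\\
|q(F,t)|&\le Cg(F).\label{G3}
\end{align}
\end{lemma}

\begin{proof}
The $M_t$ are exponentials of commuting elements of $\mathfrak g$, and conjugation by $D_s$ is conjugation by $e^{-s/3}D_s\in SL(3)$. Hence \ref{W3}, \eqref{doubling} and \eqref{coerc} bound all three left sides by $C(1+g(F))$. It remains to prove \eqref{G1} near $K_-$, \eqref{G2} near $K_+$, and \eqref{G3} near $K$.

We first check that $A(P)$ is a critical point of $W(F)-PF_{11}$ on the whole of $\GG$. The derivative of this function along $e^{sH}A(P)$ at $s=0$ is a linear form in $H\in\mathfrak g$, invariant under conjugation by $\mathcal Q$. Averaging over $\mathcal Q$ replaces $H$ by a matrix $\diag(a,b,b)\in\mathfrak g$. On such matrices the form vanishes, by the definition of $A(P)$. In view of \eqref{Gsym}, $G(\cdot,t)$ and its differential therefore vanish on $K_-$ for every $t$. The same is then true of $\partial_tG$ and $\partial_t^2G$, and Taylor's theorem gives \eqref{G1}.

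The differential of $g$ vanishes on $K$. So \eqref{Gdef} gives $\partial_tG(F,0)=-\kappa$ for $F\in K_+$, and \eqref{G2} follows.

The function $q(\cdot,t)$ is invariant under the involution $F\mapsto\Pi F\Pi$ of $\GG$. It vanishes on the fixed manifold of this involution, which consists of the block diagonal matrices and contains $K$. At a point of this manifold its differential vanishes in the tangential directions, and by invariance it also vanishes in the directions that the involution reverses. Thus $|q|\le C\dist^2(F,K)$ near $K$, and \eqref{coerc} gives \eqref{G3}.
\end{proof}

\section{Deformations of finite energy}\label{sec3}

\subsection{An order parameter}
For $y\in\Adm$ define the energy and the relative radius of gyration of a cross-section by
\[
\ee_y(x_1)=\int_\omega g(\nabla y)\,dx',\qquad
r_y(x_1)=\frac{\|y'(x_1,\cdot)-\int_\omega y'\,dx'\|_{L^2(\omega)}}{\|x'-\int_\omega x'\,dx'\|_{L^2(\omega)}} .
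\]
The function $r_y$ is locally absolutely continuous. Set
\[
J(y)=\{x_1:|r_y-\mu_+|<|r_y-\mu_-|\},\qquad Z(y)=\{x_1:r_y=\tfrac12(\mu_-+\mu_+)\}.
\]
We say that $y$ has \emph{phase} $+$ on $J(y)$ and phase $-$ elsewhere. The phase is constant on any interval that does not meet $Z(y)$.

\begin{lemma}[Rigidity of cross-sections]\label{slice}
Let $y\in\Adm$. For almost every $x_1$, with $\pm$ denoting the phase at $x_1$,
\begin{equation}\label{sliceest}
\Big|\frac{dr_y}{dx_1}\Big|^2+|r_y-\mu_\pm|^2+\int_\omega\dist^2(\nabla y,K_\pm)\,dx'\le C\ee_y .
\end{equation}
There is $c_0>0$, independent of $y$, such that
\begin{equation}\label{quantum}
\int_{s-1}^{s+1}\ee_y\,dx_1\ge c_0\qquad\text{for all }s\in Z(y).
\end{equation}
In particular, $Z(y)$ is covered by at most $\En(y)/c_0$ intervals of length $4$ centered on $Z(y)$.
\end{lemma}

\begin{proof}
Matrices in $K$ have $F_{21}=F_{31}=0$. So \eqref{coerc} gives $|dr_y/dx_1|^2\le C\|\partial_1y'\|_{L^2(\omega)}^2\le C\ee_y$. It also gives
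\[
\int_\omega\dist^2\big(\nabla'y',\mu_-SO(2)\cup\mu_+SO(2)\big)\,dx'\le C\ee_y .
\]
Since $\mu_-\ne\mu_+$, Theorem~\ref{rigid} provides a sign $i$ and $R\in SO(2)$, both depending on $x_1$, with $\|\nabla'y'-\mu_iR\|_{L^2(\omega)}^2\le C\ee_y$. Poincar\'e's inequality yields $|r_y-\mu_i|^2\le C\ee_y$. The lower blocks of $K_-$ and $K_+$ are a positive distance apart, so
\[
\dist(F,K_i)\le C\big(\dist(F,K)+|F'-\mu_iR|\big).
\]
This proves \eqref{sliceest} with the sign $i$. If $i$ is not the phase, then $|r_y-\mu_i|\ge\frac12|\mu_+-\mu_-|$. In that case $\ee_y\ge c$, and \eqref{sliceest} holds with either sign.

For \eqref{quantum}, apply the embedding $H^1(s-1,s+1)\subset L^\infty$ to $\dist(r_y,\{\mu_-,\mu_+\})$. The covering is obtained from a maximal $2$-separated subset of $Z(y)$.
\end{proof}

If $\En(y)<\infty$, then $Z(y)$ is bounded. So $y$ has a well defined phase at each end of the bar, and $r_y$ converges there to the corresponding $\mu_\pm$. By \eqref{sliceest}, the transitions are exactly the maps of finite energy with phase $-$ at $-\infty$ and phase $+$ at $+\infty$. We will look for necks in the class
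\[
\Nk=\{y\in\Adm:\En(y)<\infty,\ J(y)\text{ is bounded}\}.
\]

Both classes contain smooth maps. If $\diag(\lambda(x_1),\mu(x_1),\mu(x_1))$ is a smooth path in $\mathcal U$, then
\begin{equation}\label{ansatz}
y(x)=\Big(\int_0^{x_1}\lambda(s)\,ds,\ \mu(x_1)x'\Big)
\end{equation}
is admissible. A path that goes from $A_-$ to $A_+$ over a unit interval shows that $\sigma<\infty$. A path that stays at $A_+$ for a long time and then returns gives elements of $\Nk$ with bounded energy and arbitrarily large $|J|$.

\subsection{Compactness}

\begin{lemma}[Local compactness]\label{compact}
Let $y_n\in\Adm$ with $\sup_n\En(y_n)<\infty$. After subtracting constants and passing to a subsequence, $y_n$ converges to some $y\in\Adm$, locally uniformly and weakly in $W^{1,p}_{\rm loc}$. For bounded intervals $I$ and $|t|\le\delta_0$,
\[
\int_{\Omega_I}G(\nabla y,t)\,dx\le\liminf_{n\to\infty}\int_{\Omega_I}G(\nabla y_n,t)\,dx .
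\]
If $\int_I\ee_{y_n}\to\int_I\ee_y$, then $y_n\to y$ strongly in $W^{1,p}(\Omega_I)$.
\end{lemma}

\begin{proof}
The gradients are locally bounded in $L^p$ by \ref{W2} and \eqref{coerc}, which gives the convergence. Lower semicontinuity follows from Theorem~\ref{weak}(i), applied to $M_ty_n$. In particular the integral of $h$ is finite for the limit, so $\nabla y\in\GG$ almost everywhere. Theorem~\ref{weak}(ii) then gives $y\in\Adm$. The two terms in \ref{W2} are separately lower semicontinuous. Convergence of the energies therefore forces $\|\nabla y_n\|_{L^p(\Omega_I)}\to\|\nabla y\|_{L^p(\Omega_I)}$, and hence strong convergence.
\end{proof}

\begin{lemma}[Behavior at infinity]\label{far}
Let $y\in\Adm$ have finite energy and phase $i$ at one end of the bar. There are $R_s\in\Rot$ and $b_s\in\R^3$ such that, as $s$ tends to that end,
\[
R_s\big(y(\cdot+se_1)-b_s\big)\to A_ix\quad\text{strongly in }W^{1,p}_{\rm loc}.
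\]
Consequently,
\begin{equation}\label{advance}
y_1(x+e_1)-y_1(x)\ge\lambda_-/2\qquad\text{whenever $|x_1|$ is large},
\end{equation}
and $y_1\to\pm\infty$ uniformly as $x_1\to\pm\infty$.
\end{lemma}

\begin{proof}
The local energies of the translates tend to zero. By Lemma~\ref{compact}, any sequence of them has a subsequence that converges strongly, modulo constants, to a map $v$ with $\En(v)=0$ and $r_v\equiv\mu_i$. By \eqref{sliceest}, $\nabla v\in K_i$ almost everywhere, so $\nabla v_1=\lambda_ie_1$ and $\partial_1v'=0$. Theorem~\ref{rigid} shows that $\nabla'v'$ is constant. Thus $v$ is affine with gradient in $\Rot A_i$, which proves the first assertion. The others follow because the convergence is locally uniform and $R_s$ preserves first components.
\end{proof}

\begin{lemma}[Splitting]\label{split}
Let $y_n\in\Adm$ have bounded energies and $Z(y_n)\ne\emptyset$. Along a subsequence there are $k\ge1$, $a>0$ and points $s_n^1<\dots<s_n^k$ such that
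\[
s_n^{j+1}-s_n^j\to\infty,\qquad Z(y_n)\subset\bigcup_{j=1}^k[s_n^j-a,s_n^j+a],
\]
and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On the $k+1$ complementary intervals, taken from left to right, $y_n$ has phases $i_0,\dots,i_k$ that do not depend on $n$.
\item The translates $y_n(\cdot+s_n^je_1)$ converge as in Lemma~\ref{compact} to a map $y^j\in\Adm$ with phase $i_{j-1}$ at $-\infty$ and phase $i_j$ at $+\infty$.
\item $\En(y^j)\ge c_0$ for each $j$, and $\sum_j\En(y^j)\le\liminf_n\En(y_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the covering from Lemma~\ref{slice}. Along a subsequence the number of intervals is constant, and each distance between two centers is either bounded or tends to infinity. Group the centers that stay a bounded distance apart, and choose one point $s_n^j$ from each group. A further subsequence gives (i) and the convergence in (ii).

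The radii converge locally uniformly. So $0\in Z(y^j)$, and $\En(y^j)\ge c_0$ by \eqref{quantum}. For $x_1>a$, the value $r_{y^j}(x_1)$ is at least as close to $\mu_{i_j}$ as to the other radius. Its limit at $+\infty$ is therefore $\mu_{i_j}$, and the same reasoning applies at $-\infty$. For the last inequality, apply lower semicontinuity on the intervals $(s_n^j-a',s_n^j+a')$, which are eventually disjoint, and let $a'\to\infty$.
\end{proof}

\section{Construction of the necks}\label{sec4}

\subsection{A min--max problem}
For $y\in\Nk$ define
\[
E(y,t)=\int_\Omega G(\nabla y,t)\,dx,\qquad L(y)=-\kappa^{-1}\partial_tE(y,0).
\]
By \eqref{G1} and \eqref{sliceest}, $E(y,\cdot)$ is finite and of class $C^2$. Integrating \eqref{G1} and \eqref{G2} over cross-sections and using \eqref{sliceest}, we find a constant $C_1$ such that
\begin{align}
|\partial_t^2E(y,t)|&\le C_1\big(\En(y)+|J(y)|\big),\label{second}\\
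\big|L(y)-|J(y)|\big|&\le C_1\Big(\En(y)+\sqrt{\En(y)|J(y)|}\Big),\label{length}\\
\int_\omega G(\nabla y,t)\,dx'&\ge(1-C_1|t|)\,\ee_y(x_1)\qquad\text{for a.e. }x_1\notin J(y).\label{tail}
\end{align}
For \eqref{length} we used \eqref{G1} off $J(y)$, and \eqref{G2} with the Cauchy--Schwarz inequality on $J(y)$. Thus $L(y)$ measures the length of the neck.

Fix $\beta=2C_1+1$, and then $\delta\in(0,\delta_0]$ with $C_1\delta\le1$ and $\beta\delta\le\kappa/4$. For $\ell>1$ set
\begin{equation}\label{Phi}
f_\ell(y,t)=E(y,t)+\ell(\kappa t-\beta t^2),\qquad\Phi_\ell(y)=\max_{|t|\le\delta}f_\ell(y,t).
\end{equation}
We will minimize $\Phi_\ell$ over $\Nk$. The added term does not depend on $y$, so it exerts no force. Its linear part selects the length of the neck, and its quadratic part makes the maximizing load unique. Taking $t=0$ shows that $\Phi_\ell\ge\En\ge0$.

The least energy of a very long neck is
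\[
\gamma=\lim_{a\to\infty}\ \inf\{\En(y):y\in\Nk,\ L(y)\ge a\}.
\]
It is finite by \eqref{ansatz} and \eqref{length}. Call an unbounded set $\Len\subset(1,\infty)$ \emph{attainable} if there are $v_\ell\in\Nk$, $\ell\in\Len$, with
\begin{equation}\label{attain}
L(v_\ell)=\ell+O(1),\qquad\En(v_\ell)\to\gamma\qquad\text{as }\ell\to\infty\text{ in }\Len .
\end{equation}
Such sets always exist: choose $y_n\in\Nk$ with $1<L(y_n)\to\infty$ and $\En(y_n)\to\gamma$, and take $\Len=\bigcup_n[L(y_n),L(y_n)+1]$. For the rest of this section $\Len$ is attainable and $\ell\in\Len$ is sufficiently large.

\begin{lemma}[A priori bounds]\label{apriori}
If $y\in\Nk$ and $\Phi_\ell(y)\le\gamma+1$, then
\begin{equation}\label{concave}
\big||J(y)|-\ell\big|\le C\sqrt\ell,\qquad\partial_t^2f_\ell(y,t)\le-2\ell\quad\text{for }|t|\le\delta .
\end{equation}
Moreover, $\inf_\Nk\Phi_\ell\le\gamma+o(1)$ as $\ell\to\infty$ in $\Len$.
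\end{lemma}

\begin{proof}
We have $\En(y)\le\gamma+1$. Put $\Lambda=\ell+|J(y)|$. By \eqref{second} and Taylor's theorem,
\[
\gamma+1\ge f_\ell(y,t)\ge\kappa t\,(\ell-L(y))-C\Lambda t^2 .
\]
For large $\ell$ we may take $t=\pm\Lambda^{-1/2}$, which gives $|L(y)-\ell|\le C\sqrt\Lambda$. By \eqref{length}, $\big||J(y)|-\ell\big|\le C\sqrt{\ell+|J(y)|}$, and the first part of \eqref{concave} follows. In particular $\En(y)+|J(y)|\le3\ell$, so that $\partial_t^2f_\ell\le(3C_1-2\beta)\ell\le-2\ell$.

By \eqref{attain} and \eqref{length}, we also have $\En(v_\ell)+|J(v_\ell)|\le3\ell$. Hence the same concavity holds for $v_\ell$, and
\[
\Phi_\ell(v_\ell)\le\max_{t\in\R}\big[\En(v_\ell)+\kappa t(\ell-L(v_\ell))-\ell t^2\big]=\En(v_\ell)+\frac{\kappa^2(\ell-L(v_\ell))^2}{4\ell}\longrightarrow\gamma .\qedhere
\]
\end{proof}

\begin{proposition}[Existence of a minimizer]\label{exist}
For all large $\ell\in\Len$, the functional $\Phi_\ell$ attains its minimum on $\Nk$.
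\end{proposition}

\begin{proof}
Let $\eta=\min\{1,c_0/3\}$. By Lemma~\ref{apriori}, for large $\ell$ there is a minimizing sequence $y_n$ with $\En(y_n)\le\Phi_\ell(y_n)\le\gamma+\eta$ and $\ell/2\le|J(y_n)|\le2\ell$. Apply Lemma~\ref{split}, keeping $\ell$ fixed. Since $|J(y_n)|$ is bounded, all the phases $i_0,\dots,i_k$ are $-$. Hence every $y^j$ belongs to $\Nk$, and $J(y_n)\subset\bigcup_j[s_n^j-a,s_n^j+a]$.

We claim that $k=1$. A point outside $J(y^j)\cup Z(y^j)$ eventually lies outside $J(y_n)-s_n^j$. Fatou's lemma on $[-a,a]$ therefore gives
\[
\frac\ell2\le\sum_{j=1}^k\big(|J(y^j)|+|Z(y^j)|\big).
\]
Both $k$ and $|Z(y^j)|$ are bounded in terms of $(\gamma+1)/c_0$. So $|J(y^j)|\ge c\ell$ for some $j$, and \eqref{length} gives $L(y^j)\ge c\ell/2$. By the definition of $\gamma$, it follows that $\En(y^j)\ge\gamma-\eta$ once $\ell$ exceeds a threshold that does not depend on the sequence. If $k\ge2$, Lemma~\ref{split}(iii) would give $\gamma+\eta\ge\gamma-\eta+c_0$, which is false.

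After a translation, then, $J(y_n)\subset[-a,a]$ and $y_n$ converges to $y=y^1\in\Nk$. By \eqref{tail}, the cross-sections outside $[-a,a]$ contribute nonnegatively to $E(y_n,t)$ when $|t|\le\delta$. Thus for $a'>a$, Lemma~\ref{compact} gives
\[
\int_{\Omega_{(-a',a')}}G(\nabla y,t)\,dx\le\liminf_{n\to\infty}E(y_n,t).
\]
Letting $a'\to\infty$, we obtain $f_\ell(y,t)\le\liminf_nf_\ell(y_n,t)\le\inf_\Nk\Phi_\ell$ for every $|t|\le\delta$. So $y$ is a minimizer.
\end{proof}

Choose a minimizer $y_\ell$. By \eqref{concave}, $f_\ell(y_\ell,\cdot)$ has a unique maximizer $t_\ell\in[-\delta,\delta]$. We define
\begin{equation}\label{udef}
u_\ell=M_{t_\ell}y_\ell,\qquad P_\ell=P_*+t_\ell .
\end{equation}

\subsection{Equilibrium and bounds on the load}

\begin{lemma}[Stationarity]\label{danskin}
Let $y^s\in\Nk$ for $|s|$ small, with $y^0=y_\ell$. Suppose that $\partial_sE(y^s,t)$ exists and is continuous in $(s,t)$. Then $\partial_sE(y^s,t_\ell)|_{s=0}=0$.
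\end{lemma}

\begin{proof}
Let $t(s)$ maximize $f_\ell(y^s,\cdot)$. As $s\to0$, these functions converge uniformly to $f_\ell(y_\ell,\cdot)$, whose maximizer is unique. Hence $t(s)\to t_\ell$. By minimality,
\[
0\le\Phi_\ell(y^s)-\Phi_\ell(y_\ell)\le f_\ell(y^s,t(s))-f_\ell(y_\ell,t(s))=s\,\Big(\partial_sE(y^s,t_\ell)\big|_{s=0}\Big)+o(s).
\]
Since $s$ may have either sign, the derivative vanishes.
\end{proof}

\begin{proposition}[Equilibrium]\label{eqprop}
The map $u_\ell$ is an equilibrium, and $|t_\ell|\le C/\ell$.
\end{proposition}

\begin{proof}
Write $u=u_\ell$. It has locally finite energy by \eqref{doubling}, and $|u|\to\infty$ at both ends by Lemma~\ref{far}. Let $\Psi_s$ and $\Xi_s$ be the flows of test fields $\varphi$ and $\xi$ as in \eqref{equil}. Consider
\[
u^s=\Psi_s\circ u\qquad\text{or}\qquad u^s=u\circ\Xi_s^{-1},\qquad\text{and put}\quad y^s=M_{t_\ell}^{-1}u^s .
\]
These maps are admissible, and $u^s=u$ outside a fixed bounded slab $\Omega_I$. By \eqref{doubling}, $y^s\in\Nk$. The integral of $\partial_1u_1^s$ over $\Omega_I$ does not depend on $s$. With $N_t=M_tM_{t_\ell}^{-1}$, it follows that $E(y^s,t)$ is, up to a function of $t$ alone,
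\[
\int_{\Omega_I}W\big(N_t\nabla\Psi_s(u)\nabla u\big)\,dx\qquad\text{or}\qquad\int_{\Omega_I}W\big(N_t\nabla u\,(\nabla\Xi_s)^{-1}\big)\det\nabla\Xi_s\,dx .
\]
The $s$-derivatives of the integrands are continuous in $(s,t)$. By \ref{W3} and \eqref{doubling}, they are bounded by a multiple of $1+W(\nabla u)$. So Lemma~\ref{danskin} applies, and it gives \eqref{cauchy} and \eqref{eshelby}.

To estimate the load, take $y^s(x)=D_sy_\ell(D_s^{-1}x)$, which is admissible. By \eqref{G3} with $t=0$ and Gronwall's inequality, $g(D_sFD_s^{-1})\le e^{C|s|}g(F)$. Also $J(y^s)=e^sJ(y_\ell)$. Hence $y^s\in\Nk$, and
\[
E(y^s,t)=e^s\int_\Omega G(D_s\nabla y_\ell D_s^{-1},t)\,dx .
\]
The bound \eqref{G3} justifies differentiation under the integral and shows that the derivative is continuous. Lemma~\ref{danskin} now gives
\[
|E(y_\ell,t_\ell)|=\Big|\int_\Omega q(\nabla y_\ell,t_\ell)\,dx\Big|\le C\En(y_\ell)\le C .
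\]
Since $0\le f_\ell(y_\ell,t_\ell)\le\gamma+1$, we conclude from \eqref{Phi} that $\ell|t_\ell|\,|\kappa-\beta t_\ell|\le C$. The choice $\beta\delta\le\kappa/4$ finishes the proof.
\end{proof}

\section{Joining two fronts}\label{sec5}

In this section we assume \eqref{sym}. Given a transition, we build long necks with nearly twice its energy. Let $S=\diag(-1,1,-1)$, and fix an open disc $B\supset\overline\omega$ centered at the origin.

\begin{lemma}[U-turn]\label{uturn}
There are $T>0$, $d\in\R$ and a smooth map $\iota:\R\times B\to\R^3$ such that $\det\nabla\iota=1$, $\iota(\Omega)\subset\Omega$, and
\[
\iota(x)=x\quad\text{for }x_1\le0,\qquad\iota(x)=\mathcal Sx:=Sx+de_1\quad\text{for }x_1\ge T .
\]
\end{lemma}

\begin{proof}
We first narrow the bar and then bend it. Choose $b>0$ with $\{|x'|<2b\}\subset\omega$. Let $\Gamma$ be a smooth unit speed curve in the strip $\{x_2=0,\ |x_3|\le b\}$ that follows the axis, makes a loop, and returns along the axis:
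\[
\Gamma(s)=se_1\quad(s\le1),\qquad\Gamma(s)=(d_1-s)e_1\quad(s\ge s_1).
\]
Put $n=\dot\Gamma\times e_2$, and define the curvature $k$ by $\dot n=-k\dot\Gamma$. Set
\[
\mathcal B(s,x_2,x_3)=\Gamma(s)+x_2e_2+\varrho\,n(s),\qquad\varrho=\frac{2x_3}{1+\sqrt{1-2k(s)x_3}} .
\]
Since $\varrho-k\varrho^2/2=x_3$, the Jacobian of $\mathcal B$ is $(1-k\varrho)\partial_3\varrho=1$. For $s\le1$ the map $\mathcal B$ is the identity, and for $s\ge s_1$ it is $x\mapsto Sx+d_1e_1$. For small $\varepsilon\in(0,1)$ it is smooth on $\R\times\varepsilon B$ and maps this set into $\Omega$.

Choose a smooth $\chi:\R\to\R$ with $\dot\chi\ge1$ and $\chi(x_1)=x_1$ for $x_1\le0$. We require that $\dot\chi=\varepsilon^{-2}$ wherever $\chi\in[\frac12,s_1+1]$, and that $\dot\chi=1$ on a half-line $[T,\infty)$ with $\chi(T)>s_1+1$. Define
\[
\iota(x)=\mathcal B\big(\chi(x_1),\ \dot\chi(x_1)^{-1/2}x'\big).
\]
The inner map has Jacobian one. It sends $\Omega$ into $\Omega$ because $\omega$ is star-shaped. Where $\chi\in[\frac12,s_1+1]$ it takes values in $\R\times\varepsilon B$. Elsewhere $\mathcal B$ is a rigid motion, which preserves $\Omega$ by \eqref{sym}. All the assertions follow.
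\end{proof}

The map $\iota$ is not injective. However, conjugating a map close to the identity by $\iota$ requires only local inverses.

\begin{proposition}[Doubling a transition]\label{double}
For every transition $z$ there are $v_\ell\in\Nk$, defined for all large $\ell$, such that $L(v_\ell)=\ell+O(1)$ and $\En(v_\ell)\to2\En(z)$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
Let $z_s=R_s(z(\cdot+se_1)-b_s)$ be as in Lemma~\ref{far}, with $s\to+\infty$, and put $\zeta_s=A_+^{-1}z_s$. Then $\zeta_s$ tends to the identity in $W^{1,p}_{\rm loc}$ and locally uniformly. Let $I=[-2,T+2]$.

\emph{Step 1: the lift.} By the inverse function theorem and compactness, there are $\rho\in(0,\frac14)$ and $\rho'>0$ with the following property. For each $x\in I\times\overline\omega$, the ball $B_{2\rho}(x)$ lies in $\R\times B$, the map $\iota$ is injective on it, and $\iota(B_\rho(x))\supset B_{\rho'}(\iota(x))$. For large $s$ and $x\in\Omega_I$ there is therefore a unique $\hat\zeta_s(x)\in B_\rho(x)$ with
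\begin{equation}\label{lift}
\iota(\hat\zeta_s(x))=\zeta_s(\iota(x)).
\end{equation}
Locally, $\hat\zeta_s$ is the composition of $\zeta_s\circ\iota$ with a smooth local inverse of $\iota$. So it belongs to $W^{1,p}$, and it tends uniformly to the identity on $\Omega_I$. It equals $\zeta_s$ for $x_1\le-1$ and $\mathcal S\circ\zeta_s\circ\mathcal S$ for $x_1\ge T+1$; note that $\mathcal S^{-1}=\mathcal S$. Extend it to all of $\Omega$ by these two formulas, and set $v^s=A_+\hat\zeta_s$.

To the left of $\Omega_I$ we have $\nabla v^s=\nabla z_s$, and to the right $\nabla v^s=S\,(\nabla z_s\circ\mathcal S)\,S$. On $\Omega_I$,
\begin{equation}\label{chain}
\nabla v^s(x)=\big[A_+\nabla\iota(\hat\zeta_s(x))^{-1}A_+^{-1}\big]\,\nabla z_s(\iota(x))\,\nabla\iota(x).
\end{equation}
The outer factors lie in a fixed compact subset of $SL(3)$. In particular, $\nabla v^s\in\GG$ almost everywhere.

\emph{Step 2: injectivity.} Fix $a\in\R$. By \eqref{advance}, for large $s$ the supremum of $z_1$ over $\{x_1\le s+a\}$ equals its supremum over $\{s+a-1\le x_1\le s+a\}$. Hence the supremum of $(\zeta_s)_1$ over $\{x_1\le a\}$ tends to $a$. Taking $a=-2$ and $a=d-T-2$, we obtain for large $s$
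\[
(\hat\zeta_s)_1\le-2+\rho\quad\text{on }\{x_1\le-2\},\qquad(\hat\zeta_s)_1\ge T+2-\rho\quad\text{on }\{x_1\ge T+2\}.
\]
On $\Omega_I$ we have $|\hat\zeta_s(x)-x|<\rho$. So if $\hat\zeta_s(x)=\hat\zeta_s(\tilde x)$, there are three possibilities: both points lie in $\{x_1\le-1\}$; both lie in $\{x_1\ge T+1\}$; or both lie in $\Omega_I$ and $|x-\tilde x|<2\rho$. In each case $\zeta_s(\iota(x))=\zeta_s(\iota(\tilde x))$, and in each case $\iota(x)=\iota(\tilde x)$ implies $x=\tilde x$. Now $\zeta_s$ is injective off a null set, and the preimage of this set under $\iota$ is null. Thus $v^s\in\Adm$.

\emph{Step 3: energy and length.} On $\Omega_I$ the map $\iota$ has Jacobian one, bounded multiplicity and bounded image. So $\nabla z_s\circ\iota\to A_+$ in measure and $g(\nabla z_s\circ\iota)\to0$ in $L^1(\Omega_I)$. By \eqref{chain}, $\nabla v^s\to A_+$ in measure on $\Omega_I$. By \eqref{doubling} and \eqref{coerc},
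\[
0\le g(\nabla v^s)\le C\big(1+g(\nabla z_s\circ\iota)\big)\qquad\text{on }\Omega_I .
\]
Vitali's theorem gives $\int_{\Omega_I}g(\nabla v^s)\,dx\to0$. By \eqref{Gsym}, the energies of the two outer pieces are those of $z$ on $\{x_1<s-2\}$ and on $\{x_1<s+d-T-2\}$. Hence $\En(v^s)\to2\En(z)$. Both ends have phase $-$, so $v^s\in\Nk$.

Finally, put
\[
\Theta(s)=-\kappa^{-1}\int_{\{x_1<s\}}\partial_tG(\nabla z,0)\,dx .
\]
By \eqref{G1}, \eqref{G2} and \eqref{sliceest}, $\Theta$ is finite and continuous, and $\Theta(s)/s\to1$ as $s\to\infty$. The same decomposition of $\Omega$, together with \eqref{Gsym} and $|\partial_tG|\le C(1+g)$, shows that $L(v^s)=2\Theta(s)+O(1)$. For large $\ell$ choose $s\ge0$ with $2\Theta(s)=\ell$, and let $v_\ell=v^s$. Since $s\to\infty$ as $\ell\to\infty$, the proof is complete.
\end{proof}

\section{Proof of the main results}\label{sec6}

One further observation links long necks with transitions.

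\begin{lemma}[Long necks contain two transitions]\label{two}
Let $y_n\in\Nk$ have bounded energies and $|J(y_n)|\to\infty$. Among the limits $y^j$ in Lemma~\ref{split}, one is a transition and a later one is the mirror image of a transition. Consequently $\gamma\ge2\sigma$.
\end{lemma}

\begin{proof}
The phases $i_0$ and $i_k$ are $-$. Some $i_j$ is $+$, for otherwise $|J(y_n)|\le2ka$. The list of phases thus contains a change from $-$ to $+$, and later a change from $+$ to $-$. This proves the first assertion. Mirror images have equal energy by \eqref{Gsym}, so $\liminf_n\En(y_n)\ge2\sigma$ along the subsequence. By \eqref{length}, this applies to a sequence with $L(y_n)\to\infty$ and $\En(y_n)\to\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take an attainable union of unit intervals $\Len$, and discard its initial part so that the results of Section~\ref{sec4} apply. Define $(u_\ell,P_\ell)$ by \eqref{udef}, and put $J_\ell=J(y_\ell)$. Proposition~\ref{eqprop} shows that $u_\ell$ is an equilibrium and gives \ref{load}. Part \ref{bdd} follows from $\En(y_\ell)\le\gamma+1$, \eqref{doubling} and \eqref{coerc}.

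The estimate on $|J_\ell|$ is in \eqref{concave}. The integral bound in \ref{loc} follows from \eqref{sliceest} and the inequalities
\[
\dist\big(M_tF,\Rot A(P_*+t)\big)\le C\dist(F,K_-),\qquad\dist(M_tF,K_+)\le C\big(\dist(F,K_+)+|t|\big),
\]
since $t_\ell^2|J_\ell|\le C$. Part \ref{broad} follows from Lemma~\ref{two}, because $M_{t_\ell}$ tends to the identity.

For \ref{almost}, let $y=M_{t_\ell}^{-1}v\in\Nk$, let $\Delta(t)=E(y,t)-E(y_\ell,t)$, and denote by $m$ the integral on the right side of the claimed inequality. The left side is $\Delta(t_\ell)$. The gradients of $y$ and $y_\ell$ agree almost everywhere on $\{v=u_\ell\}$, so $|d\Delta/dt|\le Cm$ by \eqref{G1} and \eqref{doubling}. By \eqref{concave}, $f_\ell(y_\ell,t)\le\Phi_\ell(y_\ell)-\ell(t-t_\ell)^2$. Therefore
\[
0\le\Phi_\ell(y)-\Phi_\ell(y_\ell)\le\max_t\big[\Delta(t_\ell)+Cm|t-t_\ell|-\ell(t-t_\ell)^2\big]\le\Delta(t_\ell)+\frac{C^2m^2}{4\ell}.
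\]

It remains to see that the solutions are distinct. For large $\ell$ the maximizer $t_\ell$ is interior, so
\[
\ell\,(\kappa-2\beta t_\ell)=-\partial_tE(y_\ell,t_\ell),\qquad\kappa-2\beta t_\ell>0 .
\]
This expresses $\ell$ in terms of $(u_\ell,P_\ell)$, in a way that is invariant under translations and axial rotations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We have $c_0\le\sigma<\infty$ by \eqref{quantum} and \eqref{ansatz}. Apply Lemma~\ref{split} to a minimizing sequence of transitions. Since $i_0$ is $-$ and $i_k$ is $+$, some $y^j$ is a transition. Its energy is at most $\sigma$, so it is a Maxwell front. The first two variations in the proof of Proposition~\ref{eqprop} preserve the class of transitions. Differentiating $\En$ along them, and using Lemma~\ref{far}, shows that every Maxwell front is an equilibrium. This proves \ref{front}.

Now assume \eqref{sym}. Proposition~\ref{double}, applied to a Maxwell front, gives $\gamma\le2\sigma$. By Lemma~\ref{two},
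\[
\gamma=2\sigma .
\]
The same proposition then shows that a whole half-line is attainable, which proves \ref{all}.

For \ref{strong}, put $y_n=y_{\ell_n}$. Lemma~\ref{apriori} gives $\limsup_n\En(y_n)\le2\sigma$. By Lemma~\ref{two}, two of the limits in Lemma~\ref{split} have energy at least $\sigma$, and any further limit would have energy at least $c_0$. So $k=2$, the map $y^1$ is a Maxwell front, and $y^2$ is the mirror image of one. The set $J(y_n)$ differs from $(s_n^1,s_n^2)$ by a set of bounded measure. Hence $s_n^2-s_n^1=\ell_n+O(\sqrt{\ell_n})$.

Let $I\subset I'$ be bounded intervals. Lower semicontinuity on $s_n^1+(I'\setminus I)$ and on $s_n^2+I'$ yields
\[
\limsup_{n\to\infty}\int_{s_n^1+I}\ee_{y_n}\le2\sigma-\int_{I'\setminus I}\ee_{y^1}-\int_{I'}\ee_{y^2}.
\]
As $I'$ increases to $\R$, the right side tends to $\int_I\ee_{y^1}$. So the local energies converge, and Lemma~\ref{compact} gives strong convergence of the translates to $y^1$. The same argument applies to $y^2$. Since $M_{t_{\ell_n}}$ tends to the identity, the translates of $u_{\ell_n}$ have the same strong limits.
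\end{proof}

\appendix
\section{Rigidity and weak continuity}

For the reader's convenience we state the two external results used in the proofs.

\begin{theorem}[Chaudhuri and M\"uller \cite{CM}; see also \cite{DS}]\label{rigid}
Let $U\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. Let $H=\diag(h_1,\dots,h_n)$, where $h_i>0$ and $\sum_i(1-h_i)(1-\det H/h_i)>0$, and put $\mathcal K=SO(n)\cup SO(n)H$. For each $v\in W^{1,2}(U;\R^n)$ there is $R\in\mathcal K$ with
\[
\|\nabla v-R\|_{L^2(U)}\le C(U,H)\,\|\dist(\nabla v,\mathcal K)\|_{L^2(U)} .
\]
\end{theorem}

We use this only for $n=2$ and $h_1=h_2=\mu_+/\mu_-$. The sum is then $2(1-\mu_+/\mu_-)^2>0$.

\begin{theorem}\label{weak}
Let $U\subset\R^3$ be a bounded Lipschitz domain, let $p>3$, and suppose that $y_n\rightharpoonup y$ in $W^{1,p}(U;\R^3)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Weak continuity of minors \cite{Ball77})} The minors of $\nabla y_n$ converge weakly in $L^{p/3}(U)$ to those of $\nabla y$. Hence $\int_Uh(\nabla y,\cof\nabla y,\det\nabla y)\,dx$ is lower semicontinuous along the sequence for every convex, lower semicontinuous $h:\R^{19}\to[0,\infty]$.
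\item \textup{(Ciarlet and Ne\v cas \cite{CN})} Suppose that $y_n$ and $y$ have positive Jacobians almost everywhere. If each $y_n$ is injective off a null set, then so is $y$.
\end{enumerate}
\end{theorem}

In (ii), the area formula shows that injectivity off a null set is equivalent to $\int_U\det\nabla y\,dx\le|y(U)|$, which is the condition treated in \cite{CN}.

\end{document}
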